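\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}
\title[Restriction and repeated distances]{\bf Restriction theory and bounds on repeated distances in well-distributed sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Falconer's exponent $(d+1)/2$ for a single Euclidean distance is not sharp for well-distributed sets in $\RR^d$, $d\geq 16$. We lower it to a number smaller than $d/2+8/d$; the integer lattice shows that one cannot go below $d/2$. Thus a $1$-separated subset of a ball of radius $N$ repeats each distance at most $O(N^{2d-2+32/d^2})$ times, and the distances in an arbitrary Delone set have gaps $O(R^{-1+32/d^2})$ near $R$. The proof combines decoupling for the paraboloid with a bound for the $L^4$-norm of the counting function on the space of all spheres.
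\end{abstract}

\maketitle

\section{Introduction}\label{intr}
This paper connects two subjects: counting pairs of points at a prescribed distance, and Fourier restriction to the paraboloid. We use the second to obtain nearly optimal bounds for the first in high dimensions. The classical approach to a single distance treats the spheres of a given radius as a $d$-dimensional family of hypersurfaces and applies $L^2$ theory. Our starting point is that this family is itself a {\it curved} hypersurface in the $(d+1)$-dimensional space of all spheres. A set of spheres of equal radius therefore has few large Fourier coefficients in that space. On the other hand, the square of the counting function has a Fourier transform of small total mass, so it feels only the large coefficients. This allows us to replace a sum over spheres of one radius by a fourth moment over spheres of {\it all} radii. The loss in the exponent tends to zero as the dimension grows.

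\subsection{Falconer's estimate}
Let $\mu$ be a measure on the unit ball of $\RR^d$ with $\mu(B(x,r))\leq r^s$ for all $x$ and $r$. K.~Falconer \cite{fa} showed that for $s>(d+1)/2$ and $t>0$,
\begin{equation}\label{falc}
\mu\times\mu\,\{(x,y)\ :\ t\leq |x-y|\leq t+\dl\}\ll_t \dl\ .
\end{equation}
It follows that a compact set of dimension greater than $(d+1)/2$ determines a set of distances of positive measure. P.~Mattila and P.~Sj\"olin \cite{ms} showed that this set contains an interval.

For positive measure it is enough to control {\it most} distances, and here the exponent has been lowered many times (see \cite{dz}, \cite{giow}, and \cite{gsw} for well-spaced sets). The recent preprint \cite{oa1} reaches the optimal value $d/2$. Such results give no information about a given $t$. The exponent $(d+1)/2$ in \eqref{falc} is sharp for $d=2$ by an example of Mattila \cite{ma}. A.~Iosevich and S.~Senger \cite{is} extended that example to $d=3$. They also showed that the exponent is sharp in every dimension for a norm whose unit sphere contains a piece of a paraboloid. The Euclidean norm in dimension $d\geq 4$ was left open (see also \cite{oo}).

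\subsubsection{Well-distributed sets}
We consider this question for the standard discrete model. Let $A\subset\RR^d$ be a $1$-separated set in a ball of radius $N$. The analog of \eqref{falc} is the bound
\begin{equation}\label{count}
\#\{(a,b)\in A^2\ :\ \big||a-b|^2-R^2\big|\leq h\}\ll N^{2d-2}h\qquad (0\leq R\leq 2N),
\end{equation}
and the problem is to find how small $h$ can be. The exponent $s$ corresponds to the range $h\geq N^{2-d/s}$. Falconer's method gives \eqref{count} for $h\geq N^{2/(d+1)}$; see Iosevich, H.~Jorati and I.~\L aba \cite{ijl}. For subsets of $\ZZ^d$ the squared distances are integers, so $h\geq1$, or $s=d/2$, is the limit. When $A$ is part of a lattice this limit is attained, by the work of V.~Bentkus and F.~G\"otze \cite{bg} for $d\geq9$ and of G\"otze \cite{go} for $d\geq5$. Their arguments use the group structure of the lattice.

For general $A$ we know of no improvement of the exponent $2/(d+1)$. For {\it exactly} repeated distances it gives the bound $n^{2-2/(d+1)}$, where $n=N^d$. That bound has been improved by a power for arbitrary $n$-point sets, by J.~Zahl \cite{za} for $d=3$ and in \cite{oa2} for $d=2$. For $d\geq 4$ some hypothesis on the set is necessary, because of Lenz's example of two orthogonal circles.

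Put
\begin{equation}\label{sd}
s_d=\frac d2+\frac6d+\frac{3}{2(d-2)}\ ,\qquad \theta_d=2-\frac{d}{s_d}\ .
\end{equation}
For $d\geq 16$ we have $s_d<(d+1)/2$ and $s_d<d/2+8/d$. Hence $\theta_d<2/(d+1)$ and $\theta_d<32/d^2$. We will prove that, for $d\geq16$ and any $\theta>\theta_d$, the bound \eqref{count} holds for {\it every} $1$-separated set in the range
\begin{equation}\label{range}
h\geq N^{\theta}\ .
\end{equation}
In particular, a distance is repeated $O(n^{2-2/d+32/d^3})$ times, while the lattice has a distance repeated $\gg n^{2-2/d}$ times. The method also gives lower bounds. Every Delone set determines a distance within $R^{-1+\theta}$ of each large $R$. The compact sets obtained from a Delone set by Falconer's construction satisfy the conclusion of the Mattila--Sj\"olin theorem as soon as their dimension exceeds $s_d$.

Our answer is a partial one. We do not treat arbitrary measures in \eqref{falc}, we obtain nothing new for $d\leq15$, and we miss the exponent $d/2$ by $O(1/d)$. The only deep input is the decoupling theorem of J.~Bourgain and C.~Demeter \cite{bd}. The use of a restriction estimate to control the large spectrum is familiar from B.~Green's proof of Roth's theorem in the primes \cite{gr}. Our treatment of very rich spheres combines a Calder\'on--Zygmund stopping time with a count in the manner of K\H{o}v\'ari, S\'os and Tur\'an \cite{kst}.

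\section{Restriction theory}\label{restr}
This section fixes notation and records the consequence of decoupling that we need. We write $e(u)=e^{2\pi iu}$ and $p=2+4/d$. Throughout, $d\geq16$, $N\geq2$, and $\eps>0$ is arbitrarily small. Implied constants may depend on $d$, on $\eps$ and on fixed smooth functions.

\subsection{Uniform measures}
We call a positive measure $\nu$ on the closed unit ball of $\RR^d$ {\it $N$-uniform} if $\nu(B(x,1/N))\leq N^{-d}$ for all $x$. If $A$ is a $1/N$-separated subset of the ball, then $N^{-d}\sum_{a\in A}\dl_a$ is $N$-uniform up to a constant factor. Let $Y$ be a Borel set. Integrating $\nu(B(x,1/N))$ over the $1/N$-neighborhood of $Y$, we obtain
\begin{equation}\label{vol}
\nu(Y)\ll \vol\{x\ :\ \dist(x,Y)\leq 1/N\}\ .
\end{equation}
In particular $\nu$ has mass $O(1)$, and up to a constant factor it is $N'$-uniform for every $N'\in[1,N]$.

\subsection{Decoupling}
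By a {\it convex chart} we mean a smooth embedding $\Phi$ of the closed unit ball of $\RR^d$ in $\RR^{d+1}$ whose image has definite second fundamental form. The main example is $\Phi(y)=(y,|y|^2)$. Cut the ball into $O(T^{d/2})$ pieces $q$ by a grid of side $T^{-1/2}$.

\begin{theorem}[{\cite[Theorem 1.1]{bd}}]\label{dec}
Let $\Phi$ be a convex chart. Suppose that for each $q$ the Fourier transform of $G_q\in L^p(\RR^{d+1})$ is supported within distance $O(1/T)$ of $\Phi(q)$. Then
$$\Big\|\sum_q G_q\Big\|_p\ll T^\eps\Big(\sum_q\|G_q\|_p^2\Big)^{1/2}.$$
\end{theorem}
To pass from the statement in \cite{bd} to this one, split the pieces $q$ into $O(1)$ well separated families.

\begin{corollary}\label{ext}
Let $\Phi$ be a convex chart, let $\nu$ be $N$-uniform, and put $V(\zeta)=\int e(\zeta\cdot\Phi(y))\,d\nu(y)$. For $N\leq T\leq N^2$ and any fixed $C$,
\begin{equation}\label{ext-bd}
\int_{|\zeta|\leq CT}|V(\zeta)|^p\,d\zeta\ll T^{d}N^{-d+\eps}\ .
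\end{equation}
\end{corollary}
\begin{proof}
Let $\varphi$ be a Schwartz function with compactly supported Fourier transform and $|\varphi|\geq1$ on $B(0,C)$. Put
$$G_q(\zeta)=\varphi(\zeta/T)\int_q e(\zeta\cdot\Phi(y))\,d\nu(y)\ .$$
Since $T^{-1/2}\geq1/N$, we have $\|G_q\|_\infty\ll\nu(q)\ll T^{-d/2}$. Since $1/T\leq 1/N$, balls of radius $O(1/T)$ have measure $O(N^{-d})$. The Plancherel formula then gives $\|G_q\|_2^2\ll T^{d+1}\nu(q)N^{-d}$. Hence
$$\|G_q\|_p^p\leq\|G_q\|_\infty^{4/d}\|G_q\|_2^2\ll T^{d/2-1}N^{-d}\ .$$
By Theorem \ref{dec}, the integral in \eqref{ext-bd} is bounded by this quantity times $T^\eps(T^{d/2})^{p/2}=T^{d/2+1+\eps}$.
\end{proof}

\section{Euclidean distances}\label{eucl}
In this section we prove the results stated in the Introduction.

\subsection{Counting functions}
Let $\mu$ and $\nu$ be $N$-uniform, and fix $\psi\in C_c^\infty(\RR)$. We define
$$F_T(x,t)=T\int\psi\big(T(|x-y|^2-t)\big)\,d\nu(y)\ .$$
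This is the normalized mass of a shell of thickness about $1/T$ centered at $x$. The function $F_N$ reflects only the coarse distribution of $\nu$. Our main result says that for {\it every} radius, and for most centers, much thinner shells have the same normalized mass.

\begin{theorem}\label{main}
Let $d\geq16$ and $s>s_d$. There is $c=c(d,s)>0$ such that
\begin{equation}\label{main-bd}
\int\big|F_T(x,t)-F_N(x,t)\big|^2\,d\mu(x)\ll N^{-c}
\end{equation}
for all $t\in[0,4]$ and $N\leq T\leq N^{d/s}$. The implied constant depends on $d$, $s$ and $\psi$, but not on $t$ or on the $N$-uniform measures $\mu$ and $\nu$.
\end{theorem}

\subsubsection{The space of spheres}
For $w=(x,z)\in\RR^d\times\RR$ and $y\in\RR^d$, put
$$\ell_y(w)=|y|^2-2x\cdot y+z\ .$$
This is an affine function of $w$ with gradient $(-2y,1)$. For fixed $w$ its zeros in $y$ form a sphere centered at $x$, possibly degenerate or empty. The spheres of radius $\sqrt t$ are parametrized by the convex chart
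$$\Phi_t(x)=(x,|x|^2-t)\ ,\qquad \ell_y(\Phi_t(x))=|x-y|^2-t\ .$$
These charts are translates of each other. For $t\in[0,4]$ their images lie in a fixed compact subset of the interior of $\Om=[-5,5]^{d+1}$.

For a Schwartz function $m$ on $\RR$, put $\check m(u)=\int m(\al)e(\al u)\,d\al$ and
\begin{equation}\label{fm}
f_m(w)=\int\check m(\ell_y(w))\,d\nu(y)=\int m(\al)\,e(\al z)\,V(-2\al x,\al)\,d\al\ ,
\end{equation}
where $V(\xi,\tau)=\int e(\xi\cdot y+\tau|y|^2)\,d\nu(y)$. Thus $F_T(x,t)=f_m(\Phi_t(x))$ for $m(\al)=\hat\psi(\al/T)$.

We call $m$ a {\it symbol of level} $T$ if it is supported in $T/2\leq|\al|\leq2T$ and $|m^{(k)}|\ll_k T^{-k}$ for all $k\geq0$. To produce such symbols we fix $\beta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $\beta_S(\al)=\beta(\al/S)-\beta(2\al/S)$. We will deduce Theorem \ref{main} from the following bound.

\begin{proposition}\label{key}
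Let $N\leq T\leq N^2$, let $t\in[0,4]$, and let $m$ be a symbol of level $T$. Then
\begin{equation}\label{key-bd}
\int|f_m(\Phi_t(x))|^2\,d\mu(x)\ll N^\eps\big(T^{s_d}N^{-d}\big)^{d/(d+2)}\ .
\end{equation}
\end{proposition}

The main step is a bound for the $L^4$-norm of $f_m$ on $\Om$. We treat moderate values of $f_m$ by Fourier analysis and large values by geometry.

\subsection{Fourier side}
\begin{lemma}\label{trunc}
Let $N\leq T\leq N^2$ and let $m$ be a symbol of level $T$. Then
$$\int_\Om\min\big(|f_m|^2,|f_m|^4\big)\,dw\ll T^{4/d}N^{-d+\eps}\ .$$
\end{lemma}
\begin{proof}
Write $V=V'+V''$, where $V'$ is the restriction of $V$ to the set $\{|V|\leq1/T\}$. Let $f_m=f'+f''$ be the corresponding decomposition of the last integral in \eqref{fm}. Fix $x$. By the Plancherel formula in $z$,
$$\int|f''(x,z)|^2dz=\int|m(\al)V''(-2\al x,\al)|^2d\al\ll T^{p-2}J(x)\ ,$$
where $J(x)=\int_{T/2\leq|\al|\leq2T}|V(-2\al x,\al)|^p\,d\al$. By the Hausdorff--Young and H\"older inequalities,
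\begin{align*}
\int|f'(x,z)|^4dz&\leq\Big(\int|m(\al)V'(-2\al x,\al)|^{4/3}d\al\Big)^3\\
&\ll T^2\int|m(\al)V'(-2\al x,\al)|^4d\al\ll T^{p-2}J(x)\ .
\end{align*}
The substitution $\xi=-2\al x$ and Corollary \ref{ext} give
$$\int_{[-5,5]^d}J(x)\,dx\ll T^{-d}\int_{|\zeta|\leq CT}|V|^p\,d\zeta\ll N^{-d+\eps}\ .$$
It remains to note that $\min(|f_m|^2,|f_m|^4)\leq16|f'|^4+4|f''|^2$.
\end{proof}

\subsection{Geometric side}
We now count without oscillation. Put
$$\NN(w,r)=r^{-1}\,\nu\{y\ :\ |\ell_y(w)|\leq r\}\ .$$
For $w\in\Om$, the set $\{|y|\leq2:|\ell_y(w)|\leq r\}$ has volume $O(r)$, because the volume of a ball is a locally Lipschitz function of its squared radius. Hence \eqref{vol} gives
\begin{equation}\label{thick}
\NN(w,r)\ll1\qquad(w\in\Om,\ r\geq1/N)\ .
\end{equation}
Suppose that $|\check m(u)|\ll T(1+T|u|)^{-2}$, as is the case for a symbol of level $T$. Then
\begin{equation}\label{major}
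|f_m(w)|\ll\sum_{r\geq1/T}(rT)^{-1}\NN(w,r)\ ,
\end{equation}
where $r$ runs over integral powers of $2$. We also fix a power of two $C_0\geq1+3\sqrt{d+1}$. If $w$ and $w'$ lie in a cube of side $r$ and $|y|\leq1$, then
\begin{equation}\label{near}
|\ell_y(w)|\leq r\quad\Longrightarrow\quad|\ell_y(w')|\leq C_0r\ .
\end{equation}

\subsubsection{Four points on a sphere}
The next lemma shows that a thick shell of moderate mass cannot contain many very rich thin shells.

\begin{lemma}\label{four}
Let $T\leq N^2$, $1/T\leq\dl\leq r\leq1$ and $M\geq1$. Let $Q\subset\RR^{d+1}$ be a cube of side $r$, and suppose that $\NN(w_0,C_0r)\leq M$ for some $w_0\in Q$. Then
$$\int_Q\NN(w,\dl)^4\,dw\ll M^4\,T^{3/(d-2)}\vol(Q)\ .$$
\end{lemma}
\begin{proof}
Let $Y=\{y:|\ell_y(w_0)|\leq C_0r\}$, so that $\nu(Y)\ll Mr$. By \eqref{near}, only points of $Y$ contribute to $\NN(w,\dl)$ for $w\in Q$. The integral is therefore equal to
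\begin{equation}\label{expand}
\dl^{-4}\int_{Y^4}\vol\{w\in Q:|\ell_{y_i}(w)|\leq\dl,\ 1\leq i\leq4\}\,d\nu(y_1)\cdots d\nu(y_4)\ .
\end{equation}

For $i\geq2$ let $h_i$ be the distance from $y_i$ to the affine span of $y_1,\dots,y_{i-1}$. Choose a unit vector $u$ with $u\cdot(y_j-y_1)=0$ for $j<i$ and $u\cdot(y_i-y_1)=h_i$. The vector $(u,2u\cdot y_1)$ has length at most $3$. It is orthogonal to $n_j=(-2y_j,1)$ for $j<i$, and its product with $n_i$ is $-2h_i$. So $n_i$ is at distance $\gg h_i$ from the span of the preceding $n_j$. We integrate in the orthonormal coordinates obtained from $n_1,\dots,n_4$ by the Gram--Schmidt process. The volume in \eqref{expand} is then
$$\ll\vol(Q)\,\frac\dl r\prod_{i=2}^4\min\Big(1,\frac{\dl}{rh_i}\Big)=\vol(Q)\Big(\frac\dl r\Big)^4\prod_{i=2}^4\min\Big(\frac r\dl,\frac1{h_i}\Big)\ .$$

We claim that for every affine subspace $\Pi$ of dimension at most $2$,
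\begin{equation}\label{plane}
\int_Y\min\Big(\frac r\dl,\frac1{\dist(y,\Pi)}\Big)d\nu(y)\ll Mr\,T^{1/(d-2)}\ .
\end{equation}
By \eqref{vol}, the $h$-neighborhood of $\Pi$ has measure $O(h^{d-2})$ for $h\geq1/N$. Put $h_*=r^{1/(d-2)}$, so that $h_*\geq T^{-1/(d-2)}\geq1/N$. Points at distance more than $h_*$ from $\Pi$ contribute $O(Mr/h_*)$. Points at distance between $1/N$ and $h_*$ contribute $O(h_*^{d-3})=O(r/h_*)$, by a dyadic summation. The remaining points contribute $O(N^{2-d}rT)=O(r)$. This proves \eqref{plane}.

The lemma follows on integrating in \eqref{expand} over $y_4$, $y_3$, $y_2$ and $y_1$, in this order.
\end{proof}

\subsubsection{$L^4$-norm of the counting function}
We combine the two lemmas by a stopping time.

\begin{proposition}\label{L4}
Let $N\leq T\leq N^2$ and let $m$ be a symbol of level $T$. Then
$$\int_\Om|f_m|^4\,dw\ll T^{4/d+3/(d-2)}N^{-d+\eps}\ .$$
\end{proposition}
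\begin{proof}
Let $M=C_1\log N$ with a large constant $C_1$. Call a dyadic cube $Q\subset\Om$ of side $r\in[1/T,1]$ {\it heavy} if $\NN(w,r)>M$ for some $w\in Q$. By \eqref{thick}, a heavy cube has side $r<1/N$. Let $H$ be the union of the heavy cubes. It is the essentially disjoint union of the maximal ones.

We first show that
\begin{equation}\label{heavy}
\vol(H)\ll T^{4/d}N^{-d+\eps}\ .
\end{equation}
Fix $\gamma\in C_c^\infty(-\frac12,\frac12)$ with $\check\gamma\geq0$ on $\RR$ and $\check\gamma\geq1$ on $[-C_0,C_0]$. Put $\gamma_r(\al)=\gamma(r\al)$. By \eqref{near}, we have $f_{\gamma_r}>M$ at {\it every} point of a heavy cube of side $r$. Write
$$\gamma_r(\al)=\gamma_r(\al)\beta(\al/N)+\sum_{S=2N,4N,\dots}\gamma_r(\al)\beta_S(\al)\ .$$
The first term contributes $O(1)$ to $f_{\gamma_r}$, by \eqref{thick} and by \eqref{major} with $N$ in place of $T$. The other non-zero terms are symbols of levels $S\in[N,T]$, and there are at most $\log_2N$ of them. If $C_1$ is large, then at each point of $H$ we have $|f_{\gamma_r\beta_S}|\geq1$ for one of $O(\log^2N)$ pairs $(r,S)$. Lemma \ref{trunc} now gives \eqref{heavy}.

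On $\Om\setminus H$ we have $\NN(w,r)\leq M$ for all dyadic $r\geq1/T$, and so $|f_m|\ll M$ by \eqref{major}. Hence $|f_m|^4\ll M^2\min(|f_m|^2,|f_m|^4)$ there, and Lemma \ref{trunc} bounds the integral over $\Om\setminus H$.

Let $Q$ be a maximal heavy cube, of side $r$. By maximality and \eqref{thick}, we have $\NN(w,\dl)\leq M$ for all $w\in Q$ and all dyadic $\dl>r$. This includes $\dl=C_0r$, so Lemma \ref{four} applies to every $\dl\in[1/T,r]$. From \eqref{major} and the triangle inequality in $L^4(Q)$ we obtain
$$\int_Q|f_m|^4\,dw\ll M^4T^{3/(d-2)}\vol(Q)\ .$$
We sum over $Q$ and use \eqref{heavy}.
\end{proof}

\subsubsection{Proof of Proposition \ref{key}}\label{proof-key}
Fix $\omega\in C_c^\infty(\Om)$ equal to $1$ on the images of all $\Phi_t$, $t\in[0,4]$. Put $g=\omega|f_m|^2$ and $U(\zeta)=\int e(\zeta\cdot\Phi_t(x))\,d\mu(x)$. By Fourier inversion,
\begin{equation}\label{pair}
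\int|f_m(\Phi_t(x))|^2\,d\mu(x)=\int_{\RR^{d+1}}\hat g(\zeta)\,U(\zeta)\,d\zeta\ .
\end{equation}
By \eqref{fm}, $f_m$ is a superposition of plane waves with frequencies $\al(-2y,1)$. These have length at most $6T$, and the total mass of the coefficients is $O(T)$. So the Fourier transform of $|f_m|^2$ is a measure of total variation $O(T^2)$ supported in $|\zeta|\leq12T$. It follows that
$$\|\hat g\|_1\ll T^2\ ,\qquad\int_{|\zeta|>13T}|\hat g|\,d\zeta\ll T^{-d}\ .$$

Let $\kappa>0$. The part of \eqref{pair} where $|U|\leq\kappa T^{-2}$ is $O(\kappa)$. The part where $|\zeta|>13T$ is $O(T^{-d})$, since $U$ is bounded. Let $Z$ be the remaining set of frequencies. Corollary \ref{ext}, applied to $\mu$, gives
$$\int_Z|U|^2\,d\zeta\leq(T^2/\kappa)^{4/d}\int_Z|U|^p\,d\zeta\ll\kappa^{-4/d}\,T^{d+8/d}N^{-d+\eps}\ .$$
This is uniform in $t$, because $|U|$ does not depend on $t$. By the Plancherel formula and Proposition \ref{L4},
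$$\|\hat g\|_2^2\ll\int_\Om|f_m|^4\,dw\ll T^{4/d+3/(d-2)}N^{-d+\eps}\ .$$
Put $\Delta=T^{s_d}N^{-d}$. By the Cauchy--Schwarz inequality and \eqref{sd}, the integral over $Z$ is $O(N^\eps\kappa^{-2/d}\Delta)$. We choose $\kappa=\Delta^{d/(d+2)}$, which is at least $T^{-d}$, and obtain \eqref{key-bd}. \qed

\subsubsection{Proof of Theorem \ref{main}}\label{proof-main}
We have $F_T(x,t)-F_N(x,t)=f_m(\Phi_t(x))$ with $m(\al)=\hat\psi(\al/T)-\hat\psi(\al/N)$. Write
$$m=m\beta+\sum_{S=2,4,\dots}m\beta_S\ .$$
We estimate the contribution of each term in $L^2(\mu)$. Below $c$ denotes small positive constants depending on $d$ and $s$.

Note that $m(0)=0$ and $|m^{(k)}|\ll N^{-k}$. Hence the term $m\beta$ contributes $O(1/N)$. For $2\leq S\leq N$, the function $m\beta_S$ is $S/N$ times a symbol of level $S$. The measures are $S$-uniform up to a constant, so Proposition \ref{key} applies with both $N$ and $T$ replaced by $S$. Since $s_d<d$, the contribution is $O((S/N)S^{-c})=O(N^{-c})$.

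Fix $s'$ with $s_d<s'<s$. For $N<S\leq N^{d/s'}$, the function $m\beta_S$ is a symbol of level $S\leq N^2$, and $S^{s_d}N^{-d}\leq N^{-c}$. By Proposition \ref{key} its contribution is $O(N^{-c})$. So far we have used $O(\log N)$ terms.

For $S>N^{d/s'}$ we have $|f_{m\beta_S}|\ll\|m\beta_S\|_1\ll_k S(T/S)^k$ for every $k$. Since $T\leq N^{d/s}$, the sum of these terms is $O(1/N)$. \qed

\subsection{Consequences}
We fix $\theta$ with $\theta_d<\theta<1$.

\subsubsection{Repeated distances}\label{rep}
We prove \eqref{count} in the range \eqref{range}. Center the ball at the origin and let $\mu=\nu$ be a small constant multiple of $N^{-d}\sum_{a\in A}\dl_{a/N}$. Put $t=(R/N)^2$ and $T=N^2/h$. If $h\geq N$, the bound follows from \eqref{thick}. Otherwise $N\leq T\leq N^{d/s}$ with $s=d/(2-\theta)>s_d$. Take $\psi\geq0$ with $\psi\geq1$ on $[-1,1]$. Then $F_N\ll1$ by \eqref{thick}, and so $\int F_T\,d\mu\ll1$ by Theorem \ref{main}. The left side of \eqref{count} is $O(N^{2d}T^{-1}\int F_T\,d\mu)$, as required.

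\subsubsection{Delone sets}
Let $\Lm\subset\RR^d$ be $1$-separated, and suppose that every ball of radius $K$ meets $\Lm$.

\begin{corollary}\label{gap}
Let $0<\rho\leq1/10$, and let $N$ be large in terms of $d$, $\theta$, $K$ and $\rho$. For any $x_0,y_0\in\RR^d$ with $1/2\leq|x_0-y_0|\leq1$, there are $a,b\in N^{-1}\Lm$ such that $|a-x_0|\leq\rho$, $|b-y_0|\leq\rho$ and
$$\big||a-b|-|x_0-y_0|\big|\leq N^{-2+\theta}\ .$$
In particular, for all large $R$, every ball of radius $R$ contains two points of $\Lm$ whose distance is within $R^{-1+\theta}$ of $R$.
\end{corollary}
\begin{proof}
After a translation we may assume that $x_0=-y_0$. Let $\mu$ and $\nu$ give mass $N^{-d}$ to each point of $N^{-1}\Lm$ in $B(x_0,\rho)$ and in $B(y_0,\rho)$, respectively. Up to a constant they are $N'$-uniform, where $N'=N/(3K)$. Put $t=|x_0-y_0|^2$, and take $\psi\geq0$ supported in $[-2,2]$ with $\psi\geq1$ on $[-1,1]$.

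Let $|a-x_0|\leq\rho/2$. The sphere of radius $\sqrt t$ about $a$ meets $B(y_0,\rho/2)$. Hence $\gg_{K,\rho}N^{d-1}$ points $b$ of the support of $\nu$ lie within $K/N$ of this sphere. Each of them satisfies $||a-b|^2-t|\leq1/N'$. Therefore $\int F_{N'}\,d\mu\gg_{K,\rho}1$.

We apply Theorem \ref{main} with $N'$ in place of $N$, with $T=4N^{2-\theta}$, and with $s_d<s<d/(2-\theta)$. It gives $\int F_T\,d\mu>0$. So some pair satisfies $||a-b|^2-t|\leq2/T$, and then $||a-b|-\sqrt t|\leq4/T$. For the last assertion take $N=R$ and $|x_0-y_0|=1$.
\end{proof}

\subsubsection{Falconer's sets}
Let $0<s<d$, let $N_k$ be a rapidly increasing sequence, and put $\dl_k=N_k^{-d/s}$. Consider the compact set
$$E=\{x\ :\ |x|\leq1,\ \dist(x,N_k^{-1}\Lm)\leq\dl_k\ \text{for all }k\geq1\}\ .$$
It has Hausdorff dimension $s$. For $\Lm=\ZZ^d$ and $s<d/2$ this is the example in \cite{fa} of a set whose distances have measure zero.

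\begin{corollary}
If $s>s_d$ and $N_k$ increases fast enough, then every $u\in[1/2,1]$ is the distance between two points of $E$.
\end{corollary}
\begin{proof}
Choose $\theta$ with $\theta_d<\theta<2-d/s$, and put $\dl_0=1/2$. We may assume that $\dl_k\leq\dl_{k-1}/10$, that $N_k^{-2+\theta}\leq\dl_k/10$, and that Corollary \ref{gap} holds for $N=N_k$ and $\rho=\dl_{k-1}/10$.

Start with $x_0=-y_0$ at distance $u$. Given $x_{k-1}$ and $y_{k-1}$ at distance $u$, let $a,b\in N_k^{-1}\Lm$ be the points provided by Corollary \ref{gap}. Put $x_k=a$, and move $b$ by at most $\dl_k/10$ to a point $y_k$ at distance exactly $u$ from $x_k$. In this step each point moves by at most $\dl_{k-1}/5$. So $x_k$ and $y_k$ converge, and each lies within $\dl_k/4$ of its limit. The two limits belong to $E$ and are at distance $u$.
\end{proof}

\section{Spherical and hyperbolic distances}\label{curv}
In this section we carry the upper bound over to the other spaces of constant curvature. Let $X$ be a closed ball in the $d$-dimensional hyperbolic space, or a closed hemisphere of the unit sphere $S^d$. Fix $r>0$, with $r<\pi/2$ in the spherical case.

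\subsection{Conformal model}
We realize $X$ inside the closed unit ball of $\RR^d$ with the metric $4|dx|^2/(1\pm|x|^2)^2$. The upper sign refers to the sphere. On $X$ this metric is comparable to the Euclidean one. Put $\lm=\sin^2(r/2)$ in the spherical case and $\lm=\sinh^2(r/2)$ in the hyperbolic case. Two points are at distance $r$ exactly when the function
\begin{equation}\label{conf}
|x-y|^2-\lm(1\pm|x|^2)(1\pm|y|^2)=u(x)|y|^2-2x\cdot y+v(x)
\end{equation}
vanishes, where
$$u(x)=1\mp\lm-\lm|x|^2\ ,\qquad v(x)=(1\mp\lm)|x|^2-\lm\ .$$
If the distance is within $\dl$ of $r$, then \eqref{conf} is $O(\dl)$.

The function $u$ is positive on the closed unit ball, since $\lm<1/2$ in the spherical case. Hence \eqref{conf} is equal to $u(x)\,\ell_y(\Phi(x))$, where $\Phi(x)=(x,v(x))/u(x)$. The vector $(x,v,u)$ is obtained from $(x,|x|^2,1)$ by a linear map of determinant $1\mp2\lm\neq0$. So $\Phi$ parametrizes a projective image of a piece of the paraboloid. Projective maps preserve the definiteness of the second fundamental form, and therefore $\Phi$ is a convex chart.

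In Sections \ref{proof-key} and \ref{proof-main} we used only two properties of $\Phi_t$: it is a convex chart, and its image lies inside $\Om$. The cube $\Om$ can be replaced by any fixed cube with integer vertices. Thus \eqref{main-bd} holds with $\ell_y(\Phi(x))$ in place of $|x-y|^2-t$, and the argument of Section \ref{rep} gives the following result.

\begin{theorem}
Let $d\geq16$ and $\theta>\theta_d$. There is a constant $C$, depending on $X$, $r$ and $\theta$, such that for every $1/N$-separated set $A\subset X$ and every $\dl\geq N^{-2+\theta}$,
$$\#\{(a,b)\in A^2\ :\ |\dist(a,b)-r|\leq\dl\}\leq C\,\dl\,N^{2d}\ .$$
\end{theorem}

\end{document}
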